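# Pointwise error estimates for classical and fractional obstacle problems without a discrete maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite element obstacle problems are uniformly stable in the maximum norm on arbitrary quasi-uniform meshes. The result holds in every dimension, for every polynomial degree and on every polyhedral domain, and it covers the Laplacian and its fractional powers. It removes the acute-mesh hypothesis from the 1977 Baiocchi–Nitsche estimate $O(h^2|\log h|)$. It also proves Schatz's weak maximum principle on nonconvex polyhedra. Finally, it gives pointwise rates for the parabolic fractional obstacle problem for every $s\in(0,1)$, with no coupling between the time step and the mesh size.

## 1. Introduction

### Previous results

**The parabolic fractional problem.** Otárola and Salgado [1] discretized
$$\min\{u_t+(-\Delta)^su-f,\;u-\psi\}=0,\qquad u(0)=u_0, \tag{1.1}$$
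where $(-\Delta)^s$ is the spectral Dirichlet operator. For $s>3/8$ they obtained energy and $L^\infty(L^2)$ estimates of order at most $h$, containing a term $h^{1+s}\tau^{-1/2}$. They assume the regularity of Caffarelli and Figalli [2] for both the exact and the time-discrete solutions. To my knowledge, pointwise rates for fractional obstacle problems are known only for specially built monotone schemes, such as those for the stationary integral operator in [3].

**The classical problem.** The same obstruction is present for the Laplacian. The energy error is $O(h)$ by Falk's theorem. The pointwise bound $O(h^2|\log h|)$ goes back to Baiocchi and Nitsche [4]; see also [5]. Its proofs need a discrete maximum principle, usually ensured by weakly acute meshes. So do the known almost second-order $L^2$ estimates for this method; see the account in [6].

Without that principle, such rates are known for a different, regularized method [7, 6]. Christof and Meyer [8] showed that $H^2$ regularity alone does not give second order in $L^2$. A recent duality argument for a positivity-constrained method is restricted to one dimension [9].

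**The weak maximum principle.** For discrete harmonic functions, the bound $\|v\|_{L^\infty(\Omega)}\le C\|v\|_{L^\infty(\partial\Omega)}$ was proved by Schatz [10] on polygons and by Leykekhman and Li [11] on convex polyhedra. The nonconvex case is left open in [11]. Maximum-norm stability of the Ritz projection on nonconvex polyhedra is listed as open in [12], and is known on non-obtuse meshes [13].

### Setting

Let $\Omega\subset\mathbb R^d$ be a bounded polyhedral domain with a conforming simplicial mesh. Each element has diameter at most $h$ and contains a ball of radius $c_0h$.

Let $V_h\subset H_0^1(\Omega)$ be the Lagrange space of degree $p$, with interior nodes $x_i$ and nodal basis $b_i$. Write $v_i=v(x_i)$. The nodal interpolant, $L^2$ projection and Ritz projection are $I_h$, $P_h$ and $R_h$. Let $L=-\Delta$ with Dirichlet conditions, and define $L_h$ on $V_h$ by $(L_hv,w)=(\nabla v,\nabla w)$. For sequences put $\partial v^n=(v^n-v^{n-1})/\tau$.

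Let $r\not\equiv0$ be a complete Bernstein function, that is,
$$r(z)=\kappa+\int_{[0,\infty)}\frac{z}{1+az}\,d\mu(a),\qquad \kappa\ge0,\quad \mu\ge0,\quad\int\frac{d\mu}{1+a}<\infty .$$
Define
$$A_h=r(L_h),\qquad \frac1\omega=r(h^{-2})=\kappa+\int\frac{d\mu(a)}{h^2+a}.$$
This includes $A_h=L_h^s$ for $0<s\le1$, with $\omega=h^{2s}$. It also includes the extension method of [1] (Lemma 9).

### New results

**Theorem 1 (stability).** There is a constant $C=C(d,p,c_0)$ such that the following hold for every $\delta>0$.

**(a)** Let $E\in V_h$ and $\rho_i=(A_hE,b_i)$. Suppose that
$$E_i\rho_i\le0\quad\text{whenever }|E_i|>\delta. \tag{1.2}$$
Then $\|E\|_\infty\le C\delta$.

**(b)** Let $v$ be a Lagrange finite element function with arbitrary boundary values, and suppose $(\nabla v,\nabla b_i)=0$ for all $i$. Then $\|v\|_{L^\infty(\Omega)}\le C\|v\|_{L^\infty(\partial\Omega)}$.

**(c)** Let $\tau\ge\omega$, $E^n\in V_h$ and $\rho^n_i=(\partial E^n+A_hE^n,b_i)$. If $\|E^0\|_\infty\le\delta$ and (1.2) holds for every $n\ge1$, then $\|E^n\|_\infty\le C\delta$ for all $n$.

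The constant is independent of $h$, $\Omega$ and $r$. By (a), the discrete solution of an obstacle problem is uniformly Lipschitz in the obstacle, in the maximum norm.

In the next two theorems $p=1$ and $h$ is small.

**Theorem 2 (classical obstacle problem).** Let $u\in H_0^1(\Omega)\cap C(\bar\Omega)$ solve $\min\{-\Delta u-f,u-\psi\}=0$, with $f\in L^2$ and $\psi\in C(\bar\Omega)$. Let $U$ minimize $\frac12\|\nabla v\|_2^2-(f,v)$ over $v\in V_h$ with $v_i\ge\psi(x_i)$. Let $G_h$ be the maximum of $u-\psi$ on the closed elements meeting $\{u=\psi\}\cap\Omega$, with $G_h=0$ if there are none. Then
$$\|u-U\|_\infty\le C\big(\|u-R_hu\|_\infty+G_h\big).$$
In particular, if $\Omega$ is convex, $d\in\{2,3\}$ and $u,\psi\in W^{2,\infty}(\Omega)$, then on every quasi-uniform mesh
$$\|u-U\|_{L^2}+\|u-U\|_{L^\infty}\le Ch^2|\log h|\,\big(\|u\|_{W^{2,\infty}}+\|\psi\|_{W^{2,\infty}}\big).$$

The $L^\infty$ bound is sharp, since the logarithm is necessary even without an obstacle [14].

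For (1.1), put $A=L^s$ and $t_n=n\tau\le T$. Let $\bar f^n$ be the mean of $f$ over $(t_{n-1},t_n)$. With $U^0=I_hu_0$ and $\psi_i=\psi(x_i)$, the backward Euler variational inequality reads
$$(\partial U^n+A_hU^n,b_i)=(\bar f^n,b_i)+\Lambda^n_i,\qquad \min\{\Lambda_i^n,\;U_i^n-\psi_i\}=0. \tag{1.3}$$
No mass lumping is used. We take either $A_h=L_h^s$ or, for $s<1$, the extension operator of [1] specified in Section 5.

For $0<\beta<2$, say that $\Omega$ has property $(H_\beta)$ if
$$\|v\|_{C^\beta}\le C\|v\|_\infty^{1-\beta/2}\|\Delta v\|_\infty^{\beta/2}\qquad\text{for } v\in H_0^1\text{ with }\Delta v\in L^\infty .$$
Here $C^1$ means Lipschitz. For $\beta\le1$ this holds on every convex domain, by half-space barriers and interior estimates. For all $\beta<2$ it holds on rectangles and boxes, by odd reflection.

We write $\lesssim$ for an inequality up to a data-dependent constant times a fixed power of $|\log h|$.

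**Theorem 3 (parabolic problems).** Let $\Omega$ be convex and $d\in\{2,3\}$. For every time step $\tau$,
$$\max_n\|u(t_n)-U^n\|_\infty\lesssim\tau+h^\beta$$
in each of the following cases.

**(a)** $0<s<1$, $\beta=2s$, and $(H_\beta)$ holds. The data satisfy $f\in W^{1,\infty}(0,T;L^\infty)$, $A\psi\in L^\infty$, $Au_0\in L^\infty$ and $u_0\ge\psi$.

**(b)** $0<s<1$, $\beta=1+s$, and $(H_\beta)$ holds. We have $u_0=\psi$, and $f$ is continuous and nondecreasing in time. The functions $u_t$ and $Au$ are bounded in $C^{1-s}(\bar\Omega)$ on $[0,T]$, $Au=0$ on $\partial\Omega$, and
$$\|u_t(t)-u_t(t')\|_\infty\le C|t-t'|^{\vartheta}\log\big(e+|t-t'|^{-1}\big),\qquad \vartheta=\min\Big\{1,\frac{1-s}{2s}\Big\}.$$

**(c)** $s=1$, $\beta=2$, and $f$, $u_t$, $D^2u$, $D^2\psi$ are bounded.

Case (a) makes assumptions only on the data and the domain. In case (b), the Caffarelli–Figalli regularity is a hypothesis, as it is in [1], and we add boundary compatibility and monotonicity of $f$. Nothing is assumed about discrete solutions. The exponent $1+s$ is the best order with which linear elements can uniformly approximate the free boundary profile $(x\cdot e)_+^{1+s}$. I have not optimized the logarithms in Theorem 3, and graded meshes in $\Omega$ are not covered.

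### Method

We show that a local average of $E^2$ is almost a subsolution for a continuous Markov operator. We test this inequality with the solution of an adjoint problem that has absorption near the nodes where $|E|\le\delta$. The resulting error involves second derivatives of the test function. The key observation is that this error is controlled, uniformly over all scales, by the dissipation of Fisher information.

Weighted superapproximation is a classical technique of Nitsche and Schatz. The Fisher information computation in Lemma 4 is standard in entropy methods (Bakry–Émery, Jüngel–Matthes). An adjoint problem with absorption appears in [7], and the reduction of error estimates to stability appears in [5].

## 2. Weighted estimates

In Sections 2–4, the constants $c,C$ depend only on $d,p,c_0$. They are independent of a small parameter $\varepsilon$, which is fixed at the end in terms of $d,p,c_0$.

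Place $\bar\Omega$ inside a large cube, and extend functions in $V_h$ by zero and then periodically. Inner products are taken on the resulting torus, and convolutions on $\mathbb R^d$. Put
$$\ell=h/\varepsilon,\qquad k(x)=c_d\,\ell^{-d}e^{-\sqrt{1+|x|^2/\ell^2}},\qquad\int_{\mathbb R^d} k=1 .$$
Then $|\nabla k|\le k/\ell$, $|D^2k|\le Ck/\ell^2$ and $k*k\ge ck$. Let $k_x$ be the periodization of $k(\cdot-x)$. For $v\in V_h$ set $m(v)=\|k*v^2\|_\infty$. An inverse estimate gives
$$m(v)\le\|v\|_\infty^2\le C\varepsilon^{-d}m(v). \tag{2.1}$$

Throughout, $\zeta$ is smooth, positive and periodic, and $\varphi=k*\zeta$. We write $\|v\|_\varphi^2=\int\varphi v^2$. Any convolution of $k$ with a nonnegative function varies by a factor at most $e^\varepsilon$ on an element. Hence inverse estimates hold in these weighted norms.

On the torus define
$$\zeta_a=(1-a\Delta)^{-1}\zeta,\qquad\varphi_a=k*\zeta_a,\qquad \mathcal A\zeta=r(-\Delta)\zeta=\kappa\zeta-\int\Delta\zeta_a\,d\mu(a).$$
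For small $\varepsilon$ we have $\varphi-a\Delta\varphi\le(1+a/h^2)\varphi$. Apply the positive operator $(1-a\Delta)^{-1}$, and then use $-\Delta\varphi_a=(\varphi-\varphi_a)/a$. This gives
$$\varphi\le(1+a/h^2)\varphi_a,\qquad \mathcal A\varphi\le\varphi/\omega . \tag{2.2}$$

Define the Fisher information $I$ and two related quantities:
$$I(\zeta)=\int\frac{|\nabla\zeta|^2}{\zeta},\qquad H(\zeta)=\int\frac{|D^2\zeta|^2}{\zeta},\qquad J(\zeta)=I'(\zeta)[\mathcal A\zeta].$$
Both $I$ and $H$ are convex and translation invariant.

**Lemma 4.** The function $a\mapsto H(\zeta_a)$ is nonincreasing, and
$$aH(\zeta_a)\le CI(\zeta),\qquad \int H(\zeta_a)\,d\mu(a)+\frac{h^2}{\omega}H(\zeta_{h^2})\le CJ(\zeta).$$

*Proof.* Let $w=\log\zeta$. Then $I'(\zeta)[\eta]=-\int\eta(2\Delta w+|\nabla w|^2)$. Integration by parts gives
$$I'(\zeta)[-\Delta\zeta]=2\int\zeta|D^2w|^2,\qquad \int\zeta|\nabla w|^4=-\int\zeta\big(\Delta w|\nabla w|^2+2D^2w\nabla w\cdot\nabla w\big).$$
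By Cauchy–Schwarz, the second identity yields $\int\zeta|\nabla w|^4\le C\int\zeta|D^2w|^2$. Since $D^2\zeta=\zeta(D^2w+\nabla w\otimes\nabla w)$, we obtain $I'(\zeta)[-\Delta\zeta]\ge cH(\zeta)$.

Now $\zeta-\zeta_a=-a\Delta\zeta_a$, so convexity gives
$$aI'(\zeta)[-\Delta\zeta_a]\ge I(\zeta)-I(\zeta_a)\ge aI'(\zeta_a)[-\Delta\zeta_a]\ge caH(\zeta_a). \tag{2.3}$$

For $a'>a$ we have $\zeta_{a'}=\frac a{a'}\zeta_a+(1-\frac a{a'})(\zeta_a)_{a'}$, which is an average of translates of $\zeta_a$. Thus $I(\zeta_a)$ and $H(\zeta_a)$ are nonincreasing in $a$. Use the monotonicity of $H$ in (2.3) when $a\le h^2$, and that of $I$ when $a\ge h^2$. In both cases,
$$I'(\zeta)[-\Delta\zeta_a]\ge \frac{ch^2}{h^2+a}H(\zeta_{h^2}).$$
Finally, $I'(\zeta)[\kappa\zeta]=\kappa I(\zeta)\ge c\kappa h^2H(\zeta_{h^2})$. Integrating with respect to $\mu$ completes the proof. ∎

**Lemma 5.** For $v\in V_h$ put $Sv=\varphi v-I_h(\varphi v)$. Then
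$$\|Sv\|_{1/\varphi}\le C\varepsilon\|v\|_\varphi,\qquad h\|L_hv\|_\varphi\le C\|\nabla v\|_\varphi, \tag{2.4}$$
$$h^{-1}\|Sv\|_{1/\varphi}+\|\nabla Sv\|_{1/\varphi}\le C\varepsilon\|\nabla v\|_\varphi+Ch\big(m(v)H(\zeta_{h^2})\big)^{1/2}, \tag{2.5}$$
$$(L_hv,\varphi v)\ge\tfrac12(v^2,-\Delta\varphi)+\tfrac12\|\nabla v\|_\varphi^2-Ch^2m(v)H(\zeta). \tag{2.6}$$

*Proof.* On an element $K$, let $\bar v$ and $\bar\varphi$ be the values at a fixed point of $K$. The identity $Sv=(1-I_h)[(\varphi-\bar\varphi)v]$ gives the first bound in (2.4). For $w=L_hv$ it follows that
$$\tfrac12\|w\|_\varphi^2\le(w,I_h(\varphi w))=(\nabla v,\nabla I_h(\varphi w))\le Ch^{-1}\|\nabla v\|_\varphi\|w\|_\varphi ,$$
which is the second bound.

We also have $Sv=\bar v(1-I_h)\varphi+(1-I_h)[(\varphi-\bar\varphi)(v-\bar v)]$. Therefore, with all norms in $L^\infty(K)$,
$$h^{-1}\|Sv\|+\|\nabla Sv\|\le Ch\|v\|\|D^2\varphi\|+C\varepsilon\bar\varphi\|\nabla v\| .$$
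Put $\eta=\zeta_{h^2}$. Then $\varphi=(k-h^2\Delta k)*\eta$, and $k/2\le k-h^2\Delta k\le2k$. By Cauchy–Schwarz, at every point of $K$,
$$\|D^2\varphi\|_{L^\infty(K)}^2\le C(k*|D^2\eta|)^2\le C\varphi\;k*\big(|D^2\eta|^2/\eta\big).$$
Use inverse estimates and sum over $K$. Since $\int v^2\,(k*g)\le m(v)\int g$ for $g\ge0$, we obtain (2.5).

Finally,
$$(L_hv,\varphi v)=\|\nabla v\|_\varphi^2+\tfrac12(v^2,-\Delta\varphi)-(\nabla v,\nabla Sv)+(L_hv,Sv).$$
Now (2.6) follows from (2.4), (2.5), Young's inequality and $H(\zeta_{h^2})\le H(\zeta)$. ∎

**Lemma 6.** If $v\in V_h$, $a\ge0$ and $Y=(1+aL_h)^{-1}v$, then $m(Y)\le Cm(v)$.

*Proof.* Take $\zeta=k_x$. We have
$$a(L_hY,\varphi_aY)=(v-Y,\varphi_aY)\le\tfrac12(v^2-Y^2,\varphi_a).$$
Apply (2.6) with the weight $\varphi_a$, and use $\varphi_a-a\Delta\varphi_a=\varphi$. By Lemma 4 and $I(k_x)\le\ell^{-2}$,
$$(Y^2,\varphi)\le(v^2,\varphi_a)+Ch^2m(Y)\,aH(\zeta_a)\le m(v)+C\varepsilon^2m(Y).$$
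The left side equals $(k*k*Y^2)(x)\ge c(k*Y^2)(x)$. Maximize over $x$ and absorb the last term. ∎

**Lemma 7.** For $v\in V_h$ put $D_\varphi(v)=h^2\omega^{-1}\|\nabla v\|_\varphi^2+\omega\|A_hv\|_\varphi^2$. Then
$$(A_hv,\varphi v)\ge\tfrac12(k*v^2,\mathcal A\zeta)+cD_\varphi(v)-Ch^2m(v)J(\zeta).$$

*Proof.* Let $Y=(1+aL_h)^{-1}v$ and $w_a=L_hY$. Then $v=Y+aw_a$ and $A_hv=\kappa v+\int w_a\,d\mu$. For $a>0$,
$$w_av=\frac{v^2-Y^2}{2a}+\frac a2w_a^2,\qquad w_aY=\frac{v^2-Y^2}{2a}-\frac a2w_a^2 .$$
Hence
$$(w_a,\varphi v)-(w_a,\varphi_aY)\ge\tfrac12(v^2-Y^2,-\Delta\varphi_a)+\tfrac a2\|w_a\|_\varphi^2 .$$
Add (2.6) for $Y$ and $\varphi_a$, and use Lemma 6. With $e_a=a\|w_a\|_\varphi^2+\|\nabla Y\|_{\varphi_a}^2$, we get
$$(w_a,\varphi v)\ge\tfrac12(v^2,-\Delta\varphi_a)+\tfrac12e_a-Ch^2m(v)H(\zeta_a).$$
For $a=0$ this is (2.6) itself. Integrating and using Lemma 4 proves the claim with $cD_\varphi(v)$ replaced by $e/2$, where $e=\kappa\|v\|_\varphi^2+\int e_a\,d\mu$.

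It remains to show that $D_\varphi(v)\le Ce$. By (2.2) and an inverse estimate,
$$h^2\|\nabla v\|_\varphi^2\le2h^2\|\nabla Y\|_\varphi^2+Ca^2\|w_a\|_\varphi^2\le C(h^2+a)e_a .$$
Together with $h\|\nabla v\|_\varphi\le C\|v\|_\varphi$, this gives $h^2\omega^{-1}\|\nabla v\|_\varphi^2\le Ce$.

Next, $(h^2+a)\|w_a\|_\varphi^2\le Ce_a$. This is immediate for $a\ge h^2$, and follows from (2.4) and (2.2) for $a\le h^2$. By Cauchy–Schwarz,
$$\|A_hv\|_\varphi\le\kappa\|v\|_\varphi+\int\|w_a\|_\varphi\,d\mu\le C(e/\omega)^{1/2}. \qquad ∎$$

## 3. Proof of Theorem 1

For now, let $\tau>0$ be arbitrary. Let $E^0,\dots,E^N\in V_h$, and put
$$g^n=\partial E^n+A_hE^n,\quad\rho_i^n=(g^n,b_i),\quad F^n=k*(E^n)^2,\quad m=\max_{n\le N}m(E^n).$$
Assume (1.2) for $1\le n\le N$. We omit the index $n$ when it is fixed.

**Step 1: the absorption coefficient.** Let $Z$ be the set of nodes where $|E|\le\delta$, including all boundary nodes. Define
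$$\sigma=h^d\sum_{z\in Z}k_z,\qquad q=\varepsilon^3\sigma/\omega .$$
Then $0<\sigma\le C$ and $|\nabla q|\le q/\ell$. We claim that
$$\sigma F\le2\delta^2\sigma+C\ell^2\,k*|\nabla E|^2 . \tag{3.1}$$

Fix $x$. Let $\bar E$ and $\mathrm{Var}$ be the mean and variance of $E$ under the probability measure $k(x-y)\,dy$, so that $F(x)=\bar E^2+\mathrm{Var}$. This measure is a dilate of a fixed log-concave measure, and so it satisfies the Poincaré inequality
$$\mathrm{Var}\le C\ell^2(k*|\nabla E|^2)(x).$$
For $z\in Z$ we have $\bar E^2\le2\delta^2+2(E(z)-\bar E)^2$. Inverse estimates give
$$h^d\sum_{z\in Z}k_z(x)(E(z)-\bar E)^2\le C\,\mathrm{Var}.$$
These three facts prove (3.1). Consequently,
$$(qF,\zeta)\le2\delta^2(q,\zeta)+C\varepsilon D_\varphi(E). \tag{3.2}$$

**Step 2: the adjoint problem.** Fix $x_*$, set $\zeta^{N+1}=k_{x_*}$, and solve backwards in $n$:
$$\frac{\zeta^n-\zeta^{n+1}}\tau+\mathcal A\zeta^n+q^n\zeta^n=0. \tag{3.3}$$

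The solutions are smooth and positive. To see this, let $Q=\max q^n$. By Bochner subordination, $(\tau^{-1}+Q+\mathcal A)^{-1}$ is convolution with a positive measure of mass at most $(\tau^{-1}+Q)^{-1}$. The Neumann series for
$$\zeta^n=(\tau^{-1}+Q+\mathcal A)^{-1}\big[\tau^{-1}\zeta^{n+1}+(Q-q^n)\zeta^n\big]$$
therefore has nonnegative terms, and its first term is positive. It converges in every $C^j$, as one sees by giving the derivatives sufficiently small weights in the norm.

Integrating (3.3) and summing gives
$$\int\zeta^1+\tau\sum_{n=1}^N(q^n,\zeta^n)\le1. \tag{3.4}$$
Moreover,
$$I'(\zeta)[q\zeta]=\int q\frac{|\nabla\zeta|^2}\zeta+2\nabla q\cdot\nabla\zeta\ge-\int\zeta\frac{|\nabla q|^2}q\ge-\ell^{-2}(q,\zeta).$$
By convexity and (3.3),
$$I(\zeta^n)-I(\zeta^{n+1})\le I'(\zeta^n)[\zeta^n-\zeta^{n+1}]\le-\tau J(\zeta^n)+\tau\ell^{-2}(q^n,\zeta^n).$$
Summing, and using (3.4) and $I(k_{x_*})\le\ell^{-2}$, gives the key bound
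$$\tau\sum_{n=1}^NJ(\zeta^n)\le2\varepsilon^2h^{-2}. \tag{3.5}$$

**Step 3: the energy inequality.** Use the weights $\varphi^n=k*\zeta^n$, and put
$$D=D_\varphi(E),\qquad B=\sum_i\varphi_i(\delta+|E_i|)|\rho_i| .$$
By Lemma 7,
$$(g,\varphi E)\ge\tfrac12(\partial F,\zeta)+\tfrac12(F,\mathcal A\zeta)+\tfrac\tau2\|\partial E\|_\varphi^2+cD-Ch^2mJ(\zeta).$$
On the other hand, $(g,\varphi E)=\sum_i\varphi_iE_i\rho_i+(g,SE)$. By (2.5) and Lemma 4,
$$|(g,SE)|\le C\omega^{1/2}\|g\|_\varphi\big(\varepsilon D^{1/2}+h(mJ)^{1/2}\big)\le C\varepsilon\big(\omega\|g\|_\varphi^2+D\big)+C\varepsilon^{-1}h^2mJ .$$

The sign condition (1.2) implies
$$E_i\rho_i\le-\tfrac12(\delta+|E_i|)|\rho_i|+2\delta|\rho_i|\mathbf 1_Z(x_i).$$
We also have $\sum_i\varphi_i\rho_i^2\le Ch^d\|g\|_\varphi^2$ and $h^d\sum_{z\in Z}\varphi(z)=(\sigma,\zeta)$. Hence
$$\sum_i\varphi_iE_i\rho_i\le-\tfrac12B+C\delta(\sigma,\zeta)^{1/2}\|g\|_\varphi\le-\tfrac12B+\varepsilon\omega\|g\|_\varphi^2+C\varepsilon^{-4}\delta^2(q,\zeta). \tag{3.6}$$

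Combine these bounds with (3.2) and with $\omega\|g\|_\varphi^2\le2D+2\omega\|\partial E\|_\varphi^2$. For small $\varepsilon$,
$$\tfrac12(\partial F,\zeta)+\tfrac12(F,\mathcal A\zeta+q\zeta)+\mathcal R\le C\varepsilon^{-4}\delta^2(q,\zeta)+C\varepsilon^{-1}h^2mJ(\zeta),$$
where
$$\mathcal R=cD+\tfrac12B+\big(\tfrac\tau2-C\varepsilon\omega\big)\|\partial E\|_\varphi^2 .$$
Multiply by $\tau$ and sum over $n$. By (3.3), the first two terms telescope to $\frac12(F^N,k_{x_*})-\frac12(F^0,\zeta^1)$. Choose $x_*$ to maximize $F^N$. Then $k*k\ge ck$, (3.4) and (3.5) give
$$c\,m(E^N)+\tau\sum_{n=1}^N\mathcal R^n\le m(E^0)\int\zeta^1+C\varepsilon^{-4}\delta^2+C\varepsilon m. \tag{3.7}$$

**Step 4: conclusion.**

*Part (c).* Since $\tau\ge\omega$, we have $\mathcal R^n\ge0$ for small $\varepsilon$. Given a finite sequence, truncate it at an index $N$ where $m(E^n)$ is largest. If $N=0$, then $m\le\delta^2$. Otherwise (3.7) gives $m\le C\varepsilon^{-4}\delta^2$. Fix $\varepsilon$ and apply (2.1).

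*Part (a).* Take $E^n=E$ for all $n$, and $\tau=\omega$. Then $q>0$ is independent of $n$, and (3.3) gives $\int\zeta^1\le(1+\tau\min q)^{-N}$. Let $N\to\infty$ in (3.7) and conclude as before.

*Part (b).* Take $r(z)=z$, so that $\omega=h^2$, and let $\delta>\|v\|_{L^\infty(\partial\Omega)}$. Let $E\in V_h$ agree with $v$ at the interior nodes. Then $\rho_i=(\nabla(E-v),\nabla b_i)$ satisfies $|\rho_i|\le C\delta h^{d-2}$.

Moreover, $\rho_i=0$ unless $x_i$ shares an element $K$ with a boundary node. In that case $|E_i|\le h\|\nabla E\|_{L^\infty(K)}$. Since boundary nodes belong to $Z$,
$$\sum_i\varphi_iE_i\rho_i\le C\delta h^{-1}(\sigma,\zeta)^{1/2}\|\nabla E\|_\varphi\le\varepsilon D+C\varepsilon^{-4}\delta^2(q,\zeta).$$
This replaces (3.6), which was the only use of (1.2). The proof of (a), with $B$ omitted, now gives $\|E\|_\infty\le C\delta$. Hence $\|v\|_\infty\le C\delta$. ∎

## 4. Obstacle problems

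On convex domains with $d\in\{2,3\}$ we use the known estimate [10, 15]
$$\|v-R_hv\|_\infty\le C_\Omega|\log h|\,\|v-I_hv\|_\infty,\qquad v\in H_0^1\cap C(\bar\Omega). \tag{4.1}$$

**Proof of Theorem 2.** The multiplier $\lambda=-\Delta u-f$ is a nonnegative measure supported on the contact set. Put
$$\lambda_i=\langle\lambda,b_i\rangle\ge0,\qquad\Lambda_i=(\nabla U,\nabla b_i)-(f,b_i)\ge0 .$$
For $E=U-R_hu$ we have $\rho_i=\Lambda_i-\lambda_i$. Take any $\delta>\|u-R_hu\|_\infty+G_h$.

- If $E_i>\delta$, then $U_i>\psi(x_i)$. So $\Lambda_i=0$ and $\rho_i\le0$.
- If $E_i<-\delta$, then $(u-\psi)(x_i)>G_h$. No element containing $x_i$ meets the contact set, so $\lambda_i=0$ and $\rho_i\ge0$.

Theorem 1(a) gives the first estimate. If $u,\psi\in W^{2,\infty}$, then $u-\psi$ and its gradient vanish at interior contact points, so $G_h\le Ch^2\|D^2(u-\psi)\|_\infty$. Now apply (4.1). ∎

**Remark (nonconvex domains).** Estimate (4.1), and hence all of Theorem 2, also holds on a nonconvex polyhedron whose mesh extends quasi-uniformly to a fixed convex polyhedron $\tilde\Omega\supset\Omega$. This follows from Schatz's argument [10]. Extend $v$ by zero, and let $\tilde R_h$ be the Ritz projection on $\tilde\Omega$. Then $\tilde R_hv-R_hv$ is discrete harmonic in $\Omega$, with boundary values $\tilde R_hv-v$. Theorem 1(b) bounds it by $C\|\tilde R_hv-v\|_\infty$.

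The next result removes the restriction $\tau\ge\omega$ in the situations needed for Theorem 3.

**Proposition 8.** Let $U^n$ solve (1.3), with $U_i^0\ge\psi_i$. Suppose $V^n\in V_h$ satisfies $\|U^0-V^0\|_\infty\le\delta$ and, for $n\ge1$,
$$(\partial V^n+A_hV^n,b_i)=(\bar f^n,b_i)+\lambda_i^n,\qquad\lambda_i^n\ge0,$$
$$V_i^n\ge\psi_i-\delta,\qquad V_i^n\le\psi_i+\delta\ \text{ if }\lambda_i^n>0. \tag{4.2}$$
Then $\max_n\|U^n-V^n\|_\infty\le C\delta$, provided one of the following holds.

1. $\tau\ge\omega$.
2. $\omega\,\partial V_i^n\ge-\delta$ and $\omega\lambda_i^n\le\delta h^d$ for all $i,n$.
3. $\omega\,\partial V_i^n\ge-\delta$ for all $i,n$, and $\omega\,\partial V_i^n\le\delta$ whenever $\lambda_i^n>0$. In addition, $\lambda_i^n$ is nonincreasing in $n$, and $U_i^0=\psi_i$.

*Proof.* Let $E=U-V$, so that $\rho=\Lambda-\lambda$. As in the proof of Theorem 2, (4.2) implies (1.2). Case 1 is therefore Theorem 1(c).

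In the other two cases it suffices to prove
$$\omega\sum_{n=1}^N\|\partial E^n\|_{\varphi^n}^2\le C\sum_{n=1}^N(D^n+B^n). \tag{4.3}$$
Indeed, (4.3) makes $\sum\mathcal R^n\ge0$ for small $\varepsilon$, and (3.7) then concludes the proof as before.

By (2.4),
$$\sum_i\varphi_i\rho_i\,\partial E_i=(\partial E+A_hE,I_h(\varphi\,\partial E))\ge\tfrac12\|\partial E\|_\varphi^2-C\|A_hE\|_\varphi^2 .$$
Thus
$$\omega\|\partial E\|_\varphi^2\le CD+2\omega\sum_i\varphi_i\rho_i\,\partial E_i . \tag{4.4}$$
Note also that $\Lambda_i\,\partial U_i\le0$ by complementarity.

*Case 2.* If $\rho_i>0$, then $\Lambda_i>0$. So $\partial U_i\le0$ and $\omega\,\partial E_i\le\delta$. If $\rho_i<0$, then $\omega|\rho_i|\le\delta h^d$, so
$$\omega|\rho_i\,\partial E_i|\le(\delta|\rho_i|)^{1/2}(\omega h^d)^{1/2}|\partial E_i| .$$
The last term of (4.4) is therefore at most $2B+C(B\omega)^{1/2}\|\partial E\|_\varphi$. This proves (4.3).

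*Case 3.* The assumptions on $\partial V$ give $-\omega\rho_i\,\partial V_i\le\delta|\rho_i|$. Put $Q_i^n=\lambda_i^n(U_i^n-\psi_i)\ge0$ and $Q_i^0=0$. Since $\lambda_i^n$ is nonincreasing and $U_i^0=\psi_i$,
$$\rho_i^n\,\partial U_i^n\le-\lambda_i^n\,\partial U_i^n\le-\partial Q_i^n .$$
If $Q_i>0$, then $\Lambda_i=0$, and (4.2) gives $Q_i\le(\delta+|E_i|)|\rho_i|$. By (3.3) and (2.2),
$$\varphi^{n+1}-\varphi^n=\tau\big(\mathcal A\varphi^n+k*(q^n\zeta^n)\big)\le C\tau\varphi^n/\omega .$$
Summation by parts now yields
$$-\omega\sum_{n\le N}\sum_i\varphi_i^n\,\partial Q_i^n\le\frac\omega\tau\sum_{n<N}\sum_i(\varphi_i^{n+1}-\varphi_i^n)Q_i^n\le C\sum_{n\le N}B^n .$$
Summing (4.4) proves (4.3). ∎

## 5. Proof of Theorem 3

Now $p=1$, $\Omega$ is convex and $d\in\{2,3\}$. Constants may also depend on $\Omega$, $s$, $T$ and the data.

Besides (4.1), we use the standard $L^\infty$ operator bounds $\|P_h\|\le C$, $\|L_h^{-1}\|\le C$ and $\|L_h\|\le Ch^{-2}$. We also use the following $L^\infty$ estimate from [12]:
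$$\sup_{t>0}\big(\|e^{-tL_h}\|+t\|L_he^{-tL_h}\|\big)\le C .$$
It implies that, for some $\theta<\pi/2$, we have $\|(z-L_h)^{-1}\|\le C/|z|$ whenever $|\arg z|\ge\theta$. By Neumann series, the same bound holds on the whole boundary of
$$\Sigma_h=\{z: c\le|z|\le Ch^{-2},\ |\arg z|\le\theta\},$$
for suitable $c$ and $C\ge1$. For $G$ holomorphic near $\Sigma_h$, Cauchy's formula therefore gives
$$\|G(L_h)\|_{L^\infty\to L^\infty}\lesssim\sup_{\Sigma_h}|G| . \tag{5.1}$$

### The extension operator

Let $W$ be the space of continuous piecewise linear functions on the grid $y_j=\mathcal Y(j/M)^\gamma$, $0\le j\le M$, that vanish for $y\ge\mathcal Y$. As in [1], take $\gamma>3/(2s)$ and $M\approx h^{-1}$. Take $\mathcal Y=C_0|\log h|$ with $C_0$ sufficiently large.

The method of [1] uses the energy $d_s^{-1}\int y^{1-2s}|\nabla\cdot|^2$ on $V_h\otimes W$, where $d_s=2^{1-2s}\Gamma(1-s)/\Gamma(s)$. The constraint and the time derivative act only on the trace at $y=0$. Eliminating the other unknowns in an eigenbasis of $L_h$ gives (1.3), with $A_h=r(L_h)$ and
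$$r(z)=d_s^{-1}\min_{\chi\in W,\ \chi(0)=1}\mathcal B_z(\chi,\chi),\qquad \mathcal B_z(\chi,\eta)=\int_0^\infty y^{1-2s}(\chi'\eta'+z\chi\eta)\,dy .$$

**Lemma 9.** This $r$ is a complete Bernstein function, and $\sup_{\Sigma_h}|1/r(z)-z^{-s}|\lesssim h^2$. In particular, $\omega\approx h^{2s}$.

*Proof.* Diagonalize in $y$, as in [16]. Let $(\nu_j,\chi_j)$ be the eigenpairs of $\mathcal B_0$ on $W$, orthonormal in $L^2(y^{1-2s})$. Then
$$1/r(z)=d_s\sum_j\chi_j(0)^2/(z+\nu_j).$$
This is a Stieltjes function, so its reciprocal is a complete Bernstein function [17, Theorem 7.3].

Let $\Phi(x)=c_sx^sK_s(x)$, normalized by $\Phi(0)=1$, and put $G(y)=\Phi(\sqrt z\,y)$. Then $\mathcal B_z(G,\chi)=d_sz^s\chi(0)$. The Galerkin approximation $G_W\in W$ of $G$ satisfies $G_W(0)=z^s/r(z)$. By symmetry and Galerkin orthogonality,
$$d_sz^s(1-G_W(0))=\mathcal B_z(G-G_W,G-G_W).$$
Since $\operatorname{Re}z\ge|z|\cos\theta$, Céa's lemma applies uniformly. Rescale by $x=|z|^{1/2}y$ to obtain
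$$|1/r(z)-z^{-s}|\le C|z|^{-s}\mathcal E .$$
Here $\mathcal E$ is the squared best approximation error of $\Phi(e^{i\arg z/2}x)$ in $H^1(x^{1-2s})$, on the grid $X(j/M)^\gamma$ with $X=|z|^{1/2}\mathcal Y$.

For $|\arg x|\le\pi/4$, Bessel asymptotics give $|\Phi(x)|\le Ce^{-c|x|}$ and $|\Phi^{(j)}(x)|\le C|x|^{2s-j}e^{-c|x|}$ for $j=1,2$. We bound $\mathcal E$ by nodal interpolation.

- The first interval has length $XM^{-\gamma}\le1$. It contributes at most $C(XM^{-\gamma})^{2s}\le CX^{2/\gamma}M^{-2}$.
- Any other interval, near a point $x$, has length at most $CX^{1/\gamma}M^{-1}x^{1-1/\gamma}$. Together these intervals contribute at most $CX^{2/\gamma}M^{-2}\int_0^\infty x^{2s-1-2/\gamma}e^{-cx}dx$. The integral is finite because $\gamma>1/s$.
- Setting the last nodal value to zero and discarding the tail contributes at most $CMe^{-cX}$.

Finally, $|z|^{-s}X^{2/\gamma}\le C\mathcal Y^2$ and $X\ge c\mathcal Y$. This proves the estimate. Taking $z=h^{-2}$ gives $\omega\approx h^{2s}$. ∎

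### Linear estimates

Define
$$|v|_h=\sup_{|x-y|\le h}|v(x)-v(y)|\quad\text{if }\beta\le1,\qquad |v|_h=h\sup_{|x-y|\le h}|\nabla v(x)-\nabla v(y)|\quad\text{if }\beta>1 .$$
Then $\|v-I_hv\|_\infty\le C|v|_h$. If $v\ge0$ vanishes at an interior point, then $v\le|v|_h$ within distance $h$ of that point.

**Lemma 10.** Let $s<1$, $0\le\nu<1$ and $\beta=2s+\nu<2$, and assume $(H_\beta)$. Let $g=Av$ be bounded. If $\nu>0$, assume also that $g\in C^\nu(\bar\Omega)$ and $g=0$ on $\partial\Omega$. Then
$$|v|_h+\|v-A_h^{-1}P_hAv\|_\infty\lesssim h^\beta . \tag{5.2}$$

*Proof.* Let $w_\xi=(\xi+L)^{-1}g$. Then $\|Lw_\xi\|_\infty\le C\xi^{-\nu/2}$. For $\nu=0$ this is the maximum principle. For $\nu>0$ it follows by Laplace transform from $\|e^{-tL}g-g\|_\infty\le Ct^{\nu/2}$. The latter holds because $e^{-tL}g(x)$ is the expectation of $g$ along Brownian motion stopped at $\partial\Omega$.

The function $p_\xi=\partial_\xi(\xi w_\xi)=(\xi+L)^{-1}Lw_\xi$ therefore satisfies
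$$\|p_\xi\|_\infty\le C\xi^{-1-\nu/2},\qquad\|Lp_\xi\|_\infty\le C\xi^{-\nu/2}.$$
By interpolation, $(H_b)$ holds for $b\le\beta$. Applying it to $p_\xi$ and integrating from $0$ to $\xi$ gives
$$\|w_\xi\|_{C^b}\le C\xi^{(b-\nu)/2-1},\qquad\nu<b\le\beta .$$
For $\xi\le1$ we also have $\|w_\xi\|_{C^\beta}\le C$. Use $b=\beta$ for $1\le\xi\le h^{-2}$, and a fixed $b$ slightly below $\beta$ for $\xi\ge h^{-2}$. This yields
$$\int_0^\infty\xi^{-s}|w_\xi|_h\,d\xi\lesssim h^\beta .$$
Since $v=\frac{\sin\pi s}\pi\int_0^\infty\xi^{-s}w_\xi\,d\xi$, we obtain $|v|_h\lesssim h^\beta$.

Next,
$$(\xi+L_h)^{-1}P_hg-P_hw_\xi=L_h(\xi+L_h)^{-1}(R_h-P_h)w_\xi ,$$
and the right side has maximum norm $\lesssim|w_\xi|_h$ by (4.1). Integrating gives $\|L_h^{-s}P_hg-v\|_\infty\lesssim h^\beta$. By Lemma 9 and (5.1), replacing $L_h^{-s}$ by $A_h^{-1}$ costs $\lesssim h^2$. ∎

For $s=1$ and $v\in W^{2,\infty}\cap H_0^1$, estimate (5.2) holds with $\beta=2$, by (4.1).

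### Completion of the proof

**Regularity in case (a).** We first recall the standard penalty argument showing that $u_t$ and $Au$ are bounded. Let $K=\|A\psi-f\|_\infty$ and $\pi_j(x)=\min\{1,(1-jx)_+\}$. Solve
$$\partial_tu_j+Au_j=f+K\pi_j(u_j-\psi),\qquad u_j(0)=u_0 .$$
The semigroup $e^{-tA}$ is positive and contractive in $L^\infty$, and $\pi_j$ is nonincreasing. Comparison with $\psi$ gives $u_j\ge\psi$. Comparison with time translates gives
$$\|\partial_tu_j\|_\infty\le\|f\|_\infty+\|Au_0\|_\infty+K+T\|f_t\|_\infty .$$
As $j\to\infty$, $u_j$ converges to $u$, and these bounds persist. Hence in all three cases $u_t$, $Au$ and $\lambda=u_t+Au-f\ge0$ are bounded.

**The comparison sequence.** Put $u^n=u(t_n)$ and $\eta=\tau+h^\beta$. Bars denote means over a time step. Define
$$V^0=P_hu_0,\qquad\partial V^n+A_hV^n=P_h(\bar f^n+\bar\lambda^n),\qquad\lambda_i^n=(\bar\lambda^n,b_i)\ge0 .$$
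Then $\Theta^n=V^n-P_hu^n$ satisfies $\Theta^0=0$ and
$$\partial\Theta^n+A_h\Theta^n=A_h\Xi^n,\qquad\Xi^n=A_h^{-1}P_hA\bar u^n-P_hu^n .$$
By (5.2) and the boundedness of $u_t$, we have $\|\Xi^n\|_\infty\lesssim\eta$.

The integral formula for $r$ shows that $|\arg r|\le\theta$ and $|r|\le C/\omega$ on $\Sigma_h$. So (5.1) gives $\|A_h\|\lesssim1/\omega$ and
$$\|A_h(1+\tau A_h)^{-j}\|\lesssim\min\{1/(j\tau),1/\omega\}.$$
The sum of $\tau\min\{1/(j\tau),1/\omega\}$ over $j\tau\le T$ is at most $C|\log h|$. Duhamel's formula and the equation for $\Theta$ therefore give $\|\Theta^n\|_\infty+\omega\|\partial\Theta^n\|_\infty\lesssim\eta$. Thus
$$\|V^n-u^n\|_\infty+\omega\|\partial V^n-P_h\partial u^n\|_\infty\lesssim\eta . \tag{5.3}$$

If $\lambda_i^n>0$, there is a contact point $(x,t)\in\Omega\times(t_{n-1},t_n)$ with $|x-x_i|\le h$. Consequently
$$u^n(x_i)-\psi_i\le|u(t)-\psi|_h+C\tau\lesssim\eta .$$
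So (4.2) and the initial bound of Proposition 8 hold with some $\delta\lesssim\eta$. It remains to verify one of its three conditions.

**Cases (a) and (c).** Here $\omega\approx h^\beta$, and $u_t$ and $\lambda$ are bounded. By (5.3), condition 2 holds with $\delta\lesssim\eta$.

**Case (b).** If $\tau\ge\omega$, condition 1 holds. So assume $\tau<\omega$. We verify condition 3.

Since $u_0=\psi$ and $f$ is nondecreasing, comparison with time translates gives $u_t\ge0$. Suppose $u(x,t')=\psi(x)$ and $0<t<t'<T$. Then $(x,t)$ is also a contact point, and $u_t$ vanishes at both points. The function $v=u(t')-u(t)$ is nonnegative and vanishes at $x$, so $Av(x)\le0$ by positivity of $e^{-tA}$. It follows that $\lambda(x,t')\le\lambda(x,t)$. Off the contact set $\lambda(x,t')=0$. Hence $\lambda_i^n$ is nonincreasing in $n$.

Next, $\omega\|P_h\partial u^n-\partial u^n\|_\infty\le Ch^{2s}h^{1-s}$. By (5.3),
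$$\omega|\partial V_i^n-\partial u^n(x_i)|\lesssim\eta .$$
Since $\partial u^n\ge0$, this gives the required lower bound on $\partial V_i^n$. If $\lambda_i^n>0$, then $u_t$ vanishes at a nearby contact point, and therefore
$$\omega\,\partial u^n(x_i)\le C\omega\big(h^{1-s}+\tau^\vartheta\log(e+1/\tau)\big)\lesssim\eta .$$
For $s\ge1/3$, the last step uses $\tau<\omega$ and $\omega^{1+\vartheta}\approx h^{1+s}$. For $s<1/3$, it uses $\tau\log(e+1/\tau)\lesssim\tau+h^2$. So condition 3 holds with $\delta\lesssim\eta$.

In every case Proposition 8 gives $\|U^n-V^n\|_\infty\lesssim\eta$. Together with (5.3), this proves Theorem 3. ∎

The method of [1] replaces $I_h\psi$ and $I_hu_0$ by a positivity-preserving quasi-interpolant. The same proof applies after adding the maximum-norm errors of those two approximations to $\delta$.

## References

1. E. Otárola, A. J. Salgado, *Finite element approximation of the parabolic fractional obstacle problem*, SIAM J. Numer. Anal. 54 (2016).
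2. L. Caffarelli, A. Figalli, *Regularity of solutions to the parabolic fractional obstacle problem*, J. Reine Angew. Math. 680 (2013).
3. R. Han, S. Wu, H. Zhou, arXiv:2307.11987; J. P. Borthagaray, R. H. Nochetto, A. J. Salgado, C. Torres, arXiv:2405.17652.
4. C. Baiocchi, *Estimations d'erreur dans $L^\infty$ pour les inéquations à obstacle*, and J. Nitsche, *$L_\infty$-convergence of finite element approximations*, both in Lecture Notes in Math. 606 (1977).
5. C. Christof, *$L^\infty$-error estimates for the obstacle problem revisited*, Calcolo 54 (2017).
6. D. Hafemeyer, C. Kahle, J. Pfefferer, *Finite element error estimates in $L^2$ for regularized discrete approximations to the obstacle problem*, arXiv:1811.09260.
7. R. H. Nochetto, *Sharp $L^\infty$-error estimates for semilinear elliptic problems with free boundaries*, Numer. Math. 54 (1988).
8. C. Christof, C. Meyer, *A note on a priori $L^p$-error estimates for the obstacle problem*, Numer. Math. 139 (2018).
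9. G. R. Barrenechea, T. Chaumont-Frelet, *An Aubin–Nitsche lemma for a positivity-preserving finite element method*, arXiv:2606.21560.
10. A. H. Schatz, *A weak discrete maximum principle and stability of the finite element method in $L_\infty$ on plane polygonal domains*, Math. Comp. 34 (1980).
11. D. Leykekhman, B. Li, *Weak discrete maximum principle of finite element methods in convex polyhedra*, Math. Comp. 90 (2021).
12. B. Li, *Analyticity, maximal regularity and maximum-norm stability of semi-discrete finite element solutions of parabolic equations in nonconvex polyhedra*, Math. Comp. 88 (2019).
13. H. Gao, W. Qiu, arXiv:2103.05223.
14. R. Haverkamp, Numer. Math. 44 (1984); N. Kopteva, arXiv:1710.03262.
15. D. Leykekhman, B. Vexler, *Finite element pointwise results on convex polyhedral domains*, SIAM J. Numer. Anal. 54 (2016).
16. L. Banjai, J. M. Melenk, R. H. Nochetto, E. Otárola, A. J. Salgado, C. Schwab, *Tensor FEM for spectral fractional diffusion*, Found. Comput. Math. 19 (2019).
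17. R. Schilling, R. Song, Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter, 2012.
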